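\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\title[Volume minimising Lagrangian cones]{Volume minimising Lagrangian cones which are not special Lagrangian.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
Cones over Hamiltonian stationary Lagrangian submanifolds of $\CP^{n-1}$ are the candidate
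models for isolated singularities of Lagrangian volume minimisers. We prove that for every
$n\geq 4$ infinitely many of them are unique minimisers among Lagrangian integral currents,
although their mean curvature is non-zero. For $n\geq 5$ this is done by calibration. For $n=4$
our cones admit no calibration and the proof uses integrality. We also show that every
Hamiltonian stationary cone with embedded oriented link becomes minimising after an explicit
twisted product with a sphere of large dimension.
\end{abstract}
\maketitle

\section{Introduction}

An oriented Lagrangian submanifold of $\C^n$ carries an angle $\theta$, defined by
$dz_1\wedge\dots\wedge dz_n=e^{i\theta}\vol$, and its mean curvature vector is $H=J\nabla\theta$.
It is special Lagrangian when $\theta$ is constant, and then it minimises volume \cite{HL}. It is
Hamiltonian stationary Lagrangian (HSL) when $\theta$ is harmonic \cite{Oh}. The latter is the
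equation satisfied by the smooth part of anything which minimises volume among Lagrangians.

Schoen \& Wolfson proposed constructing minimal Lagrangian submanifolds by this constrained
minimisation. They found that in dimension two the minimiser can have singular points modelled on
HSL cones with $H\neq0$ \cite{SW}. Gaia, Li \& Orriols \cite{GLO} recently proved that every
stable cone of this kind minimises among Lagrangian discs. In higher dimensions there is an
existence and partial regularity theory for the Legendrian version of the problem \cite{Orr}, but
little is known about which singularities occur.

There is no shortage of candidates. A Lagrangian cone in $\C^n$ is HSL precisely when its link
projects to a HSL immersion into $\CP^{n-1}$. This is the motivation given by Hunter \& McIntosh
\cite{HM} for their classification of HSL tori in $\CP^2$, and many examples are known in every
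dimension \cite{CLU,HK,Iri,Mir}. In the other direction, a HSL cone whose link is connected and
has $b_1=0$ is special Lagrangian \cite{CY}, and in the graphical setting singularities are
modelled on special Lagrangian cones \cite{BOS}. To our knowledge it was not known, for any
$n\geq3$, whether a cone with an isolated singularity and $H\neq 0$ can be minimising. We show
that it can whenever $n\geq4$.

\begin{defn}\label{defn:min}
A \emph{regular cone} $C\subset\C^n$ is the cone over a closed, oriented, embedded Legendrian
submanifold of $S^{2n-1}$. A \emph{competitor} for $C$ is a current $T=C+S$, where $S$ is a
compactly supported integral $n$-cycle almost all of whose tangent planes are Lagrangian. Its
\emph{excess} is $\exc(T)=\|T\|(B)-\|C\|(B)$, for any ball $B$ containing the support of $S$.
We call $C$ \emph{uniquely minimising} if $\exc(T)>0$ whenever $T\neq C$.
\end{defn}

In that case the part of $C$ in the unit ball is the only solution of the Lagrangian Plateau
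problem for its link. Competitors may have any topology and any singularities, and need not be
exact. In particular, $C$ also minimises for the Legendrian problem of \cite{Orr}, since projection
from the Heisenberg group does not increase mass.

Let $p=(p_1,\dots,p_n)$ be positive integers with no common factor, put $N=\sum p_j$, and define
\[
C(p)=\Big\{z\in\C^n:\ |z_j|^2=\frac{p_j}{N}|z|^2\ \text{for all $j$},\quad
z_1^{p_1}\cdots z_n^{p_n}\in[0,\infty)\Big\}.
\]
These are the cones over homogeneous HSL tori in $\CP^{n-1}$ (cf.\ \cite{HR,Iri,Mir}). For $n=2$
they are the cones of Schoen \& Wolfson. The link is a flat torus on which
$\theta=\sum\arg z_j$ up to a constant and $|H|^2=N\sum p_j^{-1}-n^2$. So $H=0$ only for the
Harvey--Lawson cone $C(1,\dots,1)$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item For each $n\geq5$ there is $\e_n>0$ such that $C(p)$ is uniquely minimising whenever
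$\max p_j<(1+\e_n)\min p_j$.
\item The cone $C(m,m,m,m+1)\subset\C^4$ is uniquely minimising for all large $m$.
\end{enumerate}
Hence for every $n\geq4$ there are infinitely many non-congruent, uniquely minimising cones in
$\C^n$ with an isolated singularity and nowhere vanishing mean curvature.
\end{thm}

The divisibility of the Maslov class $[d\theta/2\pi]$ of $C(p)$ is the greatest common divisor of
the differences $p_i-p_j$. So for $n\geq5$ every divisibility occurs on a minimiser, whereas for
$n=2$ only Maslov index $\pm1$ is possible \cite{SW}.

Our second result shows that the phenomenon does not depend on homogeneity. Given a regular HSL
cone in $\C^k$ with link $\Sigma$, let $S^{l-1}\subset\R^l\subset\C^l$ be the real unit sphere and
set
\begin{equation}\label{eq:susp}
\Sigma_l=\Big\{\tfrac1{\sqrt3}\big(e^{2it}x,\ \sqrt2\,e^{-it}\sigma\big):\
x\in\Sigma,\ t\in\R,\ \sigma\in S^{l-1}\Big\}\subset\C^{k+l}.
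\end{equation}
This is a twisted product of the type studied in \cite{CLU,HK}.

\begin{thm}\label{thm:susp}
For every regular HSL cone, with link $\Sigma$, and every sufficiently large even $l$, the cone
over $\Sigma_l$ is regular and uniquely minimising, and has nowhere vanishing mean curvature.
\end{thm}

No stability is assumed of $\Sigma$. For example, it may be the Legendrian lift of any torus from
\cite{HM}, of any spectral genus, provided the lift is compact and embedded. Haskins \& Kapouleas
\cite{HK} observed that the abundance of stationary cones is a difficulty for any regularity theory
which relies on classifying them. Since $\Sigma$ can be read off from $\Sigma_l$, theorem
\ref{thm:susp} shows that restricting to minimising cones does not remove this difficulty.

The proofs use exact $n$-forms which are bounded by one on \emph{Lagrangian} planes only. Such a
form can calibrate a submanifold with $H\neq0$. As pointed out in \cite{GLO}, nothing of this sort
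can work for the two dimensional cones, because their multiples are not minimising. That
obstruction disappears when $n\geq5$. It is still present for the cones $C(p)\subset\C^4$ (see
\S\ref{sec:low}). There we build a form which violates the bound only on a very thin set, and
recover the loss by slicing the competitor into closed curves and applying a Poincar\'e inequality
to them. Theorem \ref{thm:susp} follows from a Lagrangian counterpart, theorem \ref{thm:criterion},
of Lawlor's curvature criterion \cite{Law}. The idea of a calibration which vanishes away from the
cone is his. For ordinary area minimising cones, the analogue of theorem \ref{thm:susp} is due to
Zhang \cite{Zh}.

We do not settle the case $n=3$. In \S\ref{sec:low} we show only that stable cones with $H\neq0$
exist there. Nor do we realise our cones as singularities of cycles in a compact
K\"ahler--Einstein manifold.

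\smallskip\noindent
\textit{Notational conventions.} A \emph{Lagrangian plane} is a unit simple $n$-vector spanning a
Lagrangian subspace. For a rectifiable current $T$ we write $\vec T$ for its oriented tangent plane
and $\|T\|$ for its mass measure. The K\"ahler form is $\omega$. The letters $c$ and $K$ denote
small and large positive constants which may change from line to line. In \S\ref{sec:toric} and
\S\ref{sec:four} they are independent of $p$ and of the competitor.

\section{Calibrating Lagrangian currents.}

By a \emph{potential} for a regular cone $C$ we mean a $C^1$ form $\Xi$ of degree $n-1$ on
$\C^n\setminus\{0\}$, which is multiplied by $t^n$ under pullback by $z\mapsto tz$ for $t>0$, and
for which $d\Xi$ restricts to the volume form of $C$.

\begin{lem}\label{lem:stokes}
Let $T=C+S$ be a competitor.
\begin{enumerate}
\item For any potential, $\exc(T)=\int(1-d\Xi(\vec T))\,d\|T\|$.
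\item If $\|T\|(U\setminus C)=0$ for some open $U\supset C\setminus\{0\}$, then $\exc(T)$ is the
mass of $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi_\e$ vanish for $|z|\leq\e$ and equal $1$ for $|z|\geq2\e$, with $|d\chi_\e|\leq2/\e$.
Then $S(d(\chi_\e\Xi))=0$. The forms $d(\chi_\e\Xi)$ are uniformly bounded and tend to $d\Xi$ away
from the origin, so $S(d\Xi)=0$. This gives (a). In (b), the constancy theorem
\cite[4.1.31]{Fed} shows that $S$ has constant multiplicity on each component of
$C\setminus\{0\}$. This multiplicity is zero because $S$ has compact support.
\end{proof}

Let $\mathbf e_j$, $\mathbf f_j=J\mathbf e_j$ be a unitary frame with dual coframe
$\mathbf e^j,\mathbf f^j$. To a real $n\times n$ matrix $B$ we assign the $n$-form
\[
\Omega_B=\sum_{i,j}B_{ij}\,\mathbf e^i\wedge
\iota_{\mathbf f_j}(\mathbf f^1\wedge\dots\wedge\mathbf f^n).
\]
For a unit vector $v\in\R^n$ the form $\Omega_{vv^t}$ is dual to a Lagrangian plane $\xi_v$, which
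spans $\R v\oplus Jv^\perp$.

\begin{lem}\label{lem:comass}
Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of the symmetric part of $B$, and let
$\xi$ be a Lagrangian plane.
\begin{enumerate}
\item If all $|\lambda_j|\leq1$ and $\sum\lambda_j^2\leq2$, then $\Omega_B(\xi)\leq1$.
\item If $0<\gamma<\lambda_1$ and $\sum_{j\geq2}\lambda_j^2\leq(\lambda_1-\gamma)^2$, then
$\Omega_B(\xi)\leq\lambda_1-\frac\gamma2|\xi-\xi_v|^2$, where $v$ is a unit eigenvector for
$\lambda_1$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $B\mapsto\Omega_B$ is $SO(n)$-equivariant, and $SO(n)$ carries any Lagrangian plane to one
of the form $\pm\bigwedge_j(\cos t_j\,\mathbf e_j+\sin t_j\,\mathbf f_j)$. On this plane
$\Omega_B=\pm\sum_jB_{jj}\cos t_j\prod_{i\neq j}\sin t_i$. By continuity we may assume that no
$\sin t_j$ is zero. Put $b_j=|B_{jj}|$ and $w_j=|\cot t_j|$, so that $b_j\leq1$ and
$\sum b_j^2\leq2$. We need $(\sum b_jw_j)^2\leq\prod(1+w_j^2)$. With $q=\sum_{i<j}w_i^2w_j^2$, the
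right hand side is at least
\[
1+|w|^2+q\geq|w|^2+2\sqrt q.
\]
If every $w_j^2\leq|w|^2/2$ then $q\geq|w|^4/4$, and the Cauchy--Schwarz inequality finishes the
proof. Otherwise we may suppose $w_1\geq|w'|$, where $w'=(w_2,\dots,w_n)$. Since
$\sqrt{2-b_1^2}\leq2-b_1$,
\[
\sum b_jw_j\leq b_1w_1+(2-b_1)|w'|\leq w_1+|w'|,
\]
while $q\geq w_1^2|w'|^2$. This proves (a). For (b), apply (a) to
$(B-\gamma vv^t)/(\lambda_1-\gamma)$ and use $\Omega_{vv^t}(\xi)=1-\frac12|\xi-\xi_v|^2$.
\end{proof}

\section{Cones over homogeneous tori.}\label{sec:toric}

\subsection{Invariant forms.}
Write $z_j=r_je^{i\phi_j}$, $x_j=r_j^2$ and $s=|z|^2/n$. The point $X=x/s$ lies in the simplex
$\Delta=\{X_j\geq0,\ \sum X_j=n\}$, whose centre is $o=(1,\dots,1)$. On $\Delta$ define
\[
P=\sqrt{X_1\cdots X_n}.
\]
Given weights $p$ we put $a=np/N\in\Delta$ and $u=X-a$, and let $\Phi\in(-\pi,\pi]$ represent
$\sum p_j\phi_j$ modulo $2\pi$. Away from the origin $C(p)$ is the set $u=0$, $\Phi=0$.

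A function $F$ and a $1$-form $W$ on the interior of $\Delta$ determine a torus invariant form
\begin{equation}\label{eq:Xi}
\Xi=\sum_jh_j\,\iota_{\partial/\partial\phi_j}(d\phi_1\wedge\dots\wedge d\phi_n),\quad
\text{where}\quad\sum_jh_j\,dx_j=s^{n/2}(F\,ds+sW).
\end{equation}
It has the homogeneity required of a potential. In the coframe $\mathbf e^j=dr_j$,
$\mathbf f^j=r_jd\phi_j$ we have $d\Xi=\Omega_B$, with
\[
B_{ij}=\frac{2r_ir_j}{r_1\cdots r_n}\frac{\partial h_j}{\partial x_i}.
\]
Let $M$ be the symmetric part of $B$, with eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. It
depends only on $X$, so we compute it at $s=1$. Represent a vector $\sum\rho_j\mathbf e_j$ by
$w=(r_j\rho_j)$ and split $w=tX+v$, where $\sum v_j=0$. Its squared length is $nt^2+g(v,v)$, for
$g(v,v)=\sum v_j^2/X_j$. Along the line $x=X+\e w$ we have $s=1+\e t$ and
$\sum h_jw_j=s^{n/2}Ft+s^{n/2-1}W(v)$, with $F$ and $W$ evaluated at $X+\e v/s$. Differentiating at
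$\e=0$ gives
\begin{equation}\label{eq:M}
P\,M(w,w)=nFt^2+t\,\big(2\,dF+(n-2)W\big)(v)+2(\partial_vW)(v).
\end{equation}

We say that $(F,W)$ is \emph{adapted} to $a$ if
\begin{equation}\label{eq:adapted}
F=P,\qquad dF=dP,\qquad(n-2)W=-2\,dP\qquad\text{at }X=a.
\end{equation}
In that case $w=X$ is an eigenvector of $M$ at $a$, with eigenvalue $1$. The corresponding plane
$\xi_{r/|r|}$ is tangent to $C(p)$, and we use it to orient $C(p)$. Thus $d\Xi$ restricts to the
volume form of $C(p)$.

\subsection{Equal weights.}
Our starting point is the following pair, which is adapted to $o$:
\begin{equation}\label{eq:base}
(F,W)=\begin{cases}\big(P^2,\ 0\big),&n\geq5,\\[2pt]
\big(\tfrac12(P^2+P^3),\ \tfrac14\,d(P^2)\big),&n=4.\end{cases}
\end{equation}
It calibrates all the rotated Harvey--Lawson cones $e^{i\psi}C(1,\dots,1)$ at once, even though
their Lagrangian angles fill the whole circle.

\begin{prop}\label{prop:base}
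For the pair \eqref{eq:base}, $\Xi$ extends to a $C^1$ form on $\C^n\setminus\{0\}$, and
$d\Xi\leq1$ on Lagrangian planes. In the interior of $\Delta$ we have $\lambda_1<1$ except at $o$.
At $o$ the eigenvalues are $1,0,\dots,0$ if $n\geq5$, and $1,-\frac12,-\frac12,-\frac12$ if $n=4$.
If $n\geq5$ the maximum of $\lambda_1$ at $o$ is non-degenerate.
\end{prop}
The proof is in appendix \ref{app}.

\subsection{Unequal weights.}
Fix a closed ball $\caD$ about $o$, in the interior of $\Delta$, on which $\lambda_1>0.95$ and
$\sum_{j\geq2}\lambda_j^2<0.81$. We will only modify \eqref{eq:base} by terms supported in the
interior of $\caD$, and so small in $C^1$ that these two inequalities persist. Then $d\Xi\leq1$
still holds on Lagrangian planes outside $\caD$. Over $\caD$ let $\xi_0$ be the plane $\xi_v$ of
the top eigenvector. By lemma \ref{lem:comass}(b),
\begin{equation}\label{eq:tilt}
d\Xi(\xi)\leq\lambda_1-\tau^2/40,\qquad\text{where }\tau=|\xi-\xi_0|.
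\end{equation}
Under an integral, $\tau$ is always evaluated on $\xi=\vec T$. Note that $\xi_0$ is spanned by one
vector in the span of the $\partial/\partial r_j$ and $n-1$ vectors in the span of the
$\partial/\partial\phi_j$.

\begin{lem}\label{lem:local}
Suppose such a modification is adapted to $a$, that $\{|u|\leq2\varrho\}\subset\caD$ for a fixed
$\varrho>0$, and that $\lambda_1\leq1-c$ on $\caD\cap\{|u|\geq\varrho\}$. Then every competitor for
$C(p)$ satisfies
\[
\exc(T)\geq\int_{|u|<\varrho}\big(1-\lambda_1+c\tau^2+cN^{-2}\Phi^2\big)\,d\|T\|.
\]
\end{lem}
\begin{proof}
Let $\chi(u)$ be a cutoff function, equal to $1$ for $|u|\leq\varrho$ and supported in
$|u|<2\varrho$, and set $\Xi'=\chi\,(1-\cos\Phi)\,\Xi$. The form
$d\Phi\wedge\Xi=(\sum p_jh_j)\,d\phi_1\wedge\dots\wedge d\phi_n$ has norm at most $KN$ and vanishes
on $\xi_0$. Also $d\Xi(\xi)\geq\frac12-K\tau$. Therefore
\[
d\Xi'(\xi)\geq\chi\,(c\Phi^2-KN|\Phi|\tau)-K|\nabla_u\chi|
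\geq\chi\,(c\Phi^2-KN^2\tau^2)-K|\nabla_u\chi|.
\]
Apply lemma \ref{lem:stokes}(a) to the potential $\Xi-c_0N^{-2}\Xi'$, for a small fixed $c_0$. By
\eqref{eq:tilt} the integrand has the stated lower bound where $|u|<\varrho$, and it is
non-negative elsewhere.
\end{proof}

Fix a cutoff function $\chi_0$, supported in the interior of $\caD$ and equal to $1$ near $o$. For
$a$ near $o$, add to $F$ the product of $\chi_0$ and an affine function, and to $W$ the product of
$\chi_0$ and a constant $1$-form, so that \eqref{eq:adapted} holds. Call the result $(F_a,W_a)$. It
depends smoothly on $a$ and equals \eqref{eq:base} when $a=o$. The simple eigenvalue $\lambda_1$ is
a smooth function of $(X,a)$. Taking $w=X$ in \eqref{eq:M} shows that $\lambda_1\geq F_a/P$, with
equality at $a$. Since $F_a/P$ is critical at $a$,
\begin{equation}\label{eq:crit}
\lambda_1(a)=1,\qquad d\lambda_1(a)=0.
\end{equation}

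\begin{proof}[Proof of theorem \ref{thm:main}(a)]
When $a=o$, the function $\lambda_1$ has a unique maximum on $\caD$, and it is non-degenerate. So
by \eqref{eq:crit} we have $\lambda_1\leq1-c|u|^2$ on $\caD$ for all $a$ near $o$. If
$\exc(T)\leq0$, lemma \ref{lem:local} shows that $u=0$ and $\Phi=0$ at $\|T\|$-almost every point of
$\{|u|<\varrho\}$. Hence $T=C(p)$ by lemma \ref{lem:stokes}(b).
\end{proof}

\section{The four dimensional case.}\label{sec:four}

Now let $n=4$ and $p=(m,m,m,m+1)$. With $\delta=1/N$ we have
\[
a=(1-\delta,\,1-\delta,\,1-\delta,\,1+3\delta).
\]
Split $u=u^\parallel+u^\perp$ orthogonally, with $u^\parallel$ a multiple of $(-1,-1,-1,3)$. Thus
$|u^\perp|^2=\frac13\sum_{i<j\leq3}(u_i-u_j)^2$.

\subsection{An approximate calibration.}
The maximum of $\lambda_1$ at $o$ is now degenerate. Moving from $o$ to $a$ improves it in the
direction $u^\parallel$, and a further correction confines any loss to a very small set.

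\begin{lem}\label{lem:approx}
There is $\gamma>0$ such that, for every sufficiently small fixed $\varrho$ and all large $N$, the
pair $(F_a+\gamma\chi_0|u|^{9/4},\,W_a)$ satisfies the hypotheses of lemma \ref{lem:local}, and
\begin{equation}\label{eq:approx}
1-\lambda_1\geq c\delta|u|^2+c|u|^{9/4}-K\delta|u^\perp|^2\qquad\text{for }|u|\leq\varrho.
\end{equation}
\end{lem}
\begin{proof}
First take $\gamma=0$, and restrict to the line $X=(1-\sigma,1-\sigma,1-\sigma,1+3\sigma)$. Use
primes for $d/d\sigma$, and abbreviate $F=F_a$, $W=W_a(X')$ and
\[
g=g(X',X')=\frac{12}{(1-\sigma)(1+3\sigma)}.
\]
Everything is invariant under permutations of the first three coordinates. So $M$ preserves the
span of $X$ and $X'$, and by \eqref{eq:M} its matrix there, in the orthonormal basis $X/2$,
$X'/\sqrt g$, is
\[
\frac1P\begin{pmatrix}F&(F'+W)/(2\sqrt g)\\(F'+W)/(2\sqrt g)&2W'/g\end{pmatrix}.
\]
At $\sigma=\delta$ this is diagonal. With $b=Pg-2W'$, second order perturbation theory gives at
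that point
\[
P\lambda_1''=F''-P''+\frac{(F''+W')^2}{2b}=\frac{(F''+W'+b)^2}{2b}-\Big(P''+\frac{Pg}2\Big).
\]
When $\delta=0$ we have $F''=-15$, $W'=-3$ and $b=18$, so the first term on the right is
$O(\delta^2)$. From $P'=-\sigma Pg/2$ we get $P''+Pg/2=-\delta(Pg)'/2=12\delta+O(\delta^2)$. Thus
\[
\lambda_1''=-12\delta+O(\delta^2).
\]
For $\delta=0$ the Hessian of $\lambda_1$ at $a=o$ is invariant under all permutations, hence
scalar, hence zero. For general $\delta$ the Hessian at $a$ is therefore $O(\delta)$, and by
symmetry it does not mix $u^\parallel$ with $u^\perp$. Using \eqref{eq:crit},
\begin{equation}\label{eq:hess}
\lambda_1\leq1-c\delta|u|^2+K\delta|u^\perp|^2+K|u|^3.
\end{equation}

Next we find the top unit eigenvector $tX+v$, still for $\gamma=0$. When $\delta=0$ the last two
terms in \eqref{eq:M} are, to leading order, $-3t\,u\cdot v-\frac12|v|^2$. Also $v=0$ at $u=0$ for
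every $\delta$. It follows that
\[
t=\tfrac12+O(|u|^2),\qquad v=-\tfrac12u+O(|u|^2+\delta|u|).
\]
Adding $\gamma f$ to $F_a$, with $f=\chi_0|u|^{9/4}$, preserves \eqref{eq:adapted}. It adds to $M$
the form $\gamma(4ft^2+2t\,df(v))/P$, whose norm is $O(\gamma|u|^{5/4})$. Near $a$ we have
$df(u)=\frac94f$, so $\lambda_1$ changes by
\[
-\gamma|u|^{9/4}\big(\tfrac18+O(|u|+\delta)\big)+O(\gamma^2|u|^{5/2}).
\]
For small $\gamma$ and $\delta$ this is at most $-\gamma|u|^{9/4}/16$, on a ball
$|u|\leq\varrho_0$ independent of both. By proposition \ref{prop:base} and compactness we may now
fix $\gamma>0$ so that, when $\delta=0$, we still have $\lambda_1<1$ on $\caD\setminus\{o\}$. For
small $\varrho$ the new term absorbs the cubic term in \eqref{eq:hess}, which gives
\eqref{eq:approx}. Finally, by continuity, $\lambda_1\leq1-c$ on $\caD\cap\{|u|\geq\varrho\}$ once
$\delta$ is small.
\end{proof}

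The negative term in \eqref{eq:approx} is dominated by $c|u|^{9/4}$ unless $|u|\leq\eta$, where
$\eta$ is a fixed multiple of $N^{-4}$. For a competitor $T$, put $\zeta^2=\tau^2+|u|^2+\Phi^2$ and
\[
E_0=\int_{|u|<\varrho}\tau^2\,d\|T\|,\qquad E=\int_{|u|<\varrho}\zeta^2\,d\|T\|.
\]
These are finite, since $\zeta=0$ on $C(p)$. Lemmas \ref{lem:local} and \ref{lem:approx} give
\begin{equation}\label{eq:excess}
\exc(T)\geq cE_0+cN^{-2}E-KN^{-1}\int_{|u|\leq\eta}|u^\perp|^2\,d\|T\|.
\end{equation}

\subsection{A Poincar\'e inequality for competitors.}
The next proposition is where we use that $T$ has integer multiplicities and agrees with a single
copy of the cone at infinity.

\begin{prop}\label{prop:poincare}
If $\varrho$ is small enough, then for all large $N$ and every competitor,
\[
\int_{|u|\leq\eta}|u^\perp|^2\,d\|T\|\leq KE_0+K\eta NE.
\]
\end{prop}
\begin{proof}
By symmetry it suffices to bound the integral of $\mu^2$, where $\mu=u_1-u_2=X_1-X_2$.

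\smallskip\noindent\textit{Step 1: slicing.}
Put $\rho=\max(|u|/\varrho,|\Phi|)$ and $U=\{\rho<1\}$. On $U$ the angles $\vt_j=\phi_j-\Phi/N$
define a point of the torus $\mathbb T=\{\sum p_j\vt_j\equiv0\}$, and $(s,u,\Phi,\vt)$ are product
coordinates. The circle of elements $(t,-t,0,0)$ acts freely on $\mathbb T$. Each orbit is
parameterised once by $\vt_1$, and $\vt_3,\vt_4$ are local coordinates on the quotient. Give
$Y=\R^+\times(\mathbb T/S^1)$ the volume form
\[
\upsilon=\pm s\,ds\wedge d\vt_3\wedge d\vt_4,
\]
and slice $T$ by the projection $U\to Y$ \cite[4.3]{Fed}. For almost every $y\in Y$ the slice $T_y$
is a locally integral $1$-cycle in the fibre. The slice of $C(p)$ is the circle $u=0$, $\Phi=0$,
and we choose the sign of $\upsilon$ so that $\vt_1$ increases along it.

Let $d\ell$ be arc length along $T_y$ for the metric $|dz|^2/s$, counted with multiplicity, and let
a dot denote the derivative along the oriented unit tangent. The coarea formula reads
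\begin{equation}\label{eq:coarea}
\int_Y\Big(\int_{T_y}f\,d\ell\Big)\upsilon=\int_Uf\mathcal J\,d\|T\|,\qquad
\mathcal J=|\vec T\llcorner\upsilon|/\sqrt s.
\end{equation}
We claim that
\begin{equation}\label{eq:point}
c-K\tau^2\leq\mathcal J\leq K,\qquad c-K\tau^2\leq\dot\vt_1\leq K,\qquad|\dot\mu|\leq K\tau.
\end{equation}
By scaling we may take $s=1$. The forms $ds$, $d\mu$ and $d\vt_j$ are bounded independently of $N$,
so there is nothing to prove unless $\tau$ is small. In that case, $\varrho$ being small, $\vec T$
is close to $\xi_{r/|r|}$. On that plane $ds,d\vt_1,d\vt_3,d\vt_4$ form a coframe, uniformly in
$N$, so $\mathcal J\geq c$ and $\dot\vt_1\geq c$. Moreover
$\mathcal J\dot\mu=\pm(\upsilon\wedge d\mu)(\vec T)$, and this is $O(\tau)$ because $ds\wedge d\mu$
vanishes on $\xi_0$. This proves \eqref{eq:point}.

\smallskip\noindent\textit{Step 2: two conserved quantities.}
Let $\chi(u,\Phi)$ be a fixed cutoff function, equal to $1$ for $\rho\leq\frac12$ and supported in
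$\rho<\frac34$. Then $|d\chi|\leq KN/\sqrt s$. Define the degree and the action of a slice by
\[
D(y)=\frac1{2\pi}T_y(\chi\,d\vt_1),\qquad A(y)=T_y(\chi\mu\,d\vt_1).
\]
For the cone they equal $1$ and $0$. We show that
\begin{equation}\label{eq:DA}
\int_Y\big(|D-1|+|A|\big)\,\upsilon\leq KNE.
\end{equation}
Take $f\in C_c^\infty(Y)$ with $|f|\leq1$, and integrate it in the variable $s$ to get
$G=\int_0^sfs\,ds$. This vanishes for small $s$, and $|G|\leq s^2$. The cycle $S=T-C(p)$
annihilates $d(\chi G\,d\vt_3\wedge d\vt_4\wedge d\vt_1)$, so
\[
2\pi\Big|\int_Yf(D-1)\,\upsilon\Big|=
\big|S(G\,d\chi\wedge d\vt_3\wedge d\vt_4\wedge d\vt_1)\big|\leq KNE.
\]
Here we used that $S=T$ and $\zeta\geq c$ on the support of $d\chi$. For the action, consider
\[
\beta=\sum x_j\,d\phi_j-d(4s\Phi/N)=\sum x_j\,d\vt_j-(4\Phi/N)\,ds.
\]
It satisfies $d\beta=2\omega$, $|\beta|\leq K\sqrt s$ and
$\upsilon\wedge\beta=s\mu\,\upsilon\wedge d\vt_1$. Let $G_1=\int_0^sf\,ds$, so that $|G_1|\leq s$,
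and apply $S$ to $d(\chi G_1\,d\vt_3\wedge d\vt_4\wedge\beta)$. The term containing $\omega$
contributes nothing, because $S$ is Lagrangian. Hence
\[
\Big|\int_YfA\,\upsilon\Big|=\big|S(G_1\,d\chi\wedge d\vt_3\wedge d\vt_4\wedge\beta)\big|\leq KNE.
\]
Taking suprema over $f$ proves \eqref{eq:DA}.

\smallskip\noindent\textit{Step 3: a single slice.}
Put $e_0=\int_{T_y}\tau^2d\ell$ and $e=\int_{T_y}\zeta^2d\ell$. We show that for almost every $y$,
\begin{equation}\label{eq:slice}
\int_{T_y\cap\{|u|\leq\eta\}}\mu^2\,d\ell\leq Ke_0+K\eta\,\big(Ne+|D-1|+|A|\big).
\end{equation}
By \eqref{eq:point} and the inequality $1-\chi\leq K\zeta^2$, the slice has length at most
$K(1+e+|D-1|)$. Since $|\mu|\leq2\eta$ on the domain of integration, \eqref{eq:slice} is clear
unless $Ne+|D-1|$ is less than a small constant of our choosing. We assume that it is.

Restrict the slice to $\{\rho<t\}$ for a generic $t\in(\frac34,1)$. By \cite[4.2.25]{Fed} the
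result is a countable sum, without cancellation, of oriented Lipschitz curves, each of which is
closed or has its ends on $\rho=t$. A curve which meets both $\{\rho\geq\frac12\}$ and
$\{\rho\leq\frac14\}$ would contribute at least $c/N$ to $e$, because $|\dot\rho|\leq KN$. This is
excluded. So the curves which meet $\{\rho\geq\frac12\}$ stay where $\zeta\geq c$, and have total
length at most $Ke$.

The other curves are closed and lie where $\chi=1$. Each has an integer degree with respect to
$\vt_1$. By \eqref{eq:point}, those of degree at most zero also have total length at most $Ke$.
Discarding all the curves just described changes $D$ and $A$ by at most $Ke$, and the left hand
side of \eqref{eq:slice} by at most $K\eta^2e$. The degrees of the remaining curves are positive
integers whose sum is within $|D-1|+Ke<1$ of $1$. So exactly one curve $\Gamma$ remains, and it has
degree one.

The length of $\Gamma$ is bounded. By \eqref{eq:point} and the Cauchy--Schwarz inequality, the
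oscillation of $\mu$ on $\Gamma$ is at most $K\sqrt{e_0}$. We also have $\int_\Gamma d\vt_1=2\pi$
and $|\int_\Gamma\mu\,d\vt_1|\leq|A|+Ke$. Therefore
\[
|\mu|\leq K(\sqrt{e_0}+|A|+e)\quad\text{on }\Gamma.
\]
Where in addition $|\mu|\leq2\eta$, this gives $\mu^2\leq Ke_0+K\eta(|A|+e)$, and \eqref{eq:slice}
follows.

\smallskip
Finally, integrate \eqref{eq:slice} over $Y$. By \eqref{eq:coarea} and \eqref{eq:DA},
\[
\int_{U\cap\{|u|\leq\eta\}}\mu^2\mathcal J\,d\|T\|\leq KE_0+K\eta NE.
\]
On $U$ we have $1\leq K\mathcal J+K\tau^2$, and on $\{|u|\leq\eta\}\setminus U$ we have
$\Phi^2\geq1$. So removing the factor $\mathcal J$ and the restriction to $U$ costs only a constant
factor and an additional $K\eta^2E$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}(b)]
Since $\eta\leq KN^{-4}$, proposition \ref{prop:poincare} and \eqref{eq:excess} give
\[
\exc(T)\geq(c-KN^{-1})E_0+(cN^{-2}-KN^{-4})E.
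\]
For large $N$, therefore, $\exc(T)\leq0$ forces $E=0$. Then $T=C(p)$ by lemma
\ref{lem:stokes}(b).
\end{proof}

\section{Cones over arbitrary links.}

\subsection{A criterion in high dimensions.}
Recall that a closed submanifold $\Sigma$ of Euclidean space has \emph{reach} at least $1/\Lambda$
if every point at distance less than $1/\Lambda$ from it has a unique nearest point on it. By
\cite[4.18]{Fed1} this is equivalent to
\begin{equation}\label{eq:reach}
\operatorname{dist}(x'-x,T_x\Sigma)\leq\tfrac\Lambda2|x'-x|^2\qquad\text{for all }x,x'\in\Sigma.
\end{equation}
In that case, for a normal vector $\nu$ at $x$, the shape operator satisfies
$\|S_\nu\|\leq\Lambda|\nu|$, and $x$ is the point nearest to $x+\nu$ if $|\nu|<1/\Lambda$.

\begin{thm}\label{thm:criterion}
For every $\Lambda>1$ there is $n_0$ with the following property. Let $C\subset\C^n$ be a regular
HSL cone, with $n\geq n_0$, whose link $\Sigma$ has reach at least $1/\Lambda$. Suppose the vector
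field $Z=\nabla\theta/(n-2)$ on $\Sigma$ satisfies $|Z|\leq1-1/\Lambda$, and that $\nabla Z$ has
operator norm at most $\Lambda$. Then $C$ is uniquely minimising.
\end{thm}
\begin{proof}
In this proof all constants depend only on $\Lambda$, and not on $n$. A vector normal to $C$ at
$x\in\Sigma$ has the form $\nu=J(\psi x+v)$, with $\psi\in\R$ and $v\in T_x\Sigma$. The point
$(x+\nu)/|x+\nu|$ differs from $x$ by a vector normal to $\Sigma$ of length at most $|\nu|$. Hence
$z=r(x+\nu)$, for $r>0$ and $|\nu|<1/\Lambda$, defines coordinates on a neighbourhood of
$C\setminus\{0\}$. Put
\[
t=\la Z,v\ra,\qquad G=\big(1-n^{3/2}|\nu|^2\big)_+^2,\qquad
\Xi=\frac{r^n}n\,G\,e^{-nt}\,\big(\vol_\Sigma+d\psi\wedge\iota_Z\vol_\Sigma\big).
\]
For large $n$ this extends by zero to a potential for $C$. We will show that on Lagrangian planes,
wherever $G>0$,
\begin{equation}\label{eq:goal}
d\Xi\leq G+Kn|\nu|^2\leq1-(n^{3/2}-Kn)|\nu|^2.
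\end{equation}
The theorem then follows from lemma \ref{lem:stokes}.

We work at $r=1$, and note that $|\nu|\leq n^{-3/4}$. Decompose
\[
dz=\alpha_0x+\alpha+J(\beta_0x+\beta),
\]
where $\alpha$ and $\beta$ take values in $T_x\Sigma$. Their components $\alpha_i,\beta_i$ in an
oriented orthonormal basis $\mathbf e_1,\dots,\mathbf e_{n-1}$, together with $\alpha_0,\beta_0$,
form an orthonormal coframe, and $\omega=\sum_{i\geq0}\alpha_i\wedge\beta_i$. We choose the basis so
that $(I-S_\nu)Z=k\mathbf e_1$ with $k\geq0$. For large $n$ we have $k\leq1-c$. Differentiating
$z=r(x+\nu)$, and writing $Dv$ for the covariant differential, gives
\begin{gather*}
dr=\alpha_0,\qquad dx=(I-S_\nu)^{-1}\alpha,\\
d\psi=\beta_0-\psi\alpha_0+\la v,dx\ra,\qquad Dv=\beta-v\alpha_0-\psi\,dx.
\end{gather*}

Since $C$ is HSL, $Z$ is divergence free, and so the last factor in $\Xi$ is closed. That factor is
also decomposable:
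\[
\vol_\Sigma+d\psi\wedge\iota_Z\vol_\Sigma=\bigwedge_i\la dx+Z\,d\psi,\mathbf e_i\ra
=\frac{(\alpha_1+k\,d\psi)\wedge\hat\alpha}{\det(I-S_\nu)},
\]
where $\hat\alpha=\alpha_2\wedge\dots\wedge\alpha_{n-1}$. Consequently
\begin{equation}\label{eq:dXi}
d\Xi=\frac{e^{-nt}}{\det(I-S_\nu)}\,\Theta\wedge\hat\alpha,\qquad
\Theta=\Big(G(\alpha_0-dt)+\frac{dG}n\Big)\wedge(\alpha_1+k\,d\psi).
\end{equation}
We have $\tr S_\nu=\la H,\nu\ra=(n-2)t$. So the scalar factor in \eqref{eq:dXi} is at most
$\exp(-2t+n\Lambda^2|\nu|^2)$. The formulae above also give
\begin{align*}
\alpha_0-dt&=(1+t)\alpha_0-k\beta_1+\e_0,\\
\alpha_1+k\,d\psi&=(1+t)\alpha_1+k\beta_0+\e_1,\\
dG/n&=4\sqrt{nG}\,\big(|\nu|^2\alpha_0-\psi\beta_0-\la v,\beta\ra\big),
\end{align*}
where $\e_i$ is a $1$-form of norm at most $K|\nu|$ with no $\alpha_i$ component. Therefore
\[
\Theta=A\,\alpha_0\wedge\alpha_1+Gk^2\,\beta_0\wedge\beta_1
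+Gk\,(\alpha_0\wedge\beta_0+\alpha_1\wedge\beta_1)+\Theta',
\]
where $\Theta'$ has no $\alpha_0\wedge\alpha_1$ component, $|\Theta'|\leq K\sqrt{nG}\,|\nu|$, and
\[
G(1-K|\nu|)\leq A\leq G(1+2t)+K\sqrt n\,|\nu|^2.
\]

The third term of $\Theta$ contributes $Gk\,\omega\wedge\hat\alpha$, which vanishes on a Lagrangian
plane $\xi$. The other terms are evaluated on the contraction of $\xi$ with $\hat\alpha$, which is
a simple $2$-vector of norm at most one. On a unit simple $2$-vector put
$y=1-|\alpha_0\wedge\alpha_1|$. Then $|\beta_0\wedge\beta_1|\leq y$ by Wirtinger's inequality, and
$\Theta'$ takes a value at most $|\Theta'|\sqrt{2y}$. Since $A-Gk^2\geq cG$,
\begin{align*}
(\Theta\wedge\hat\alpha)(\xi)&\leq\max_{y\geq0}\big(A-cGy+|\Theta'|\sqrt{2y}\big)\\
&\leq A+K|\Theta'|^2/G\ \leq\ G(1+2t)+Kn|\nu|^2.
\end{align*}
As $(1+2t)e^{-2t}\leq1$ and $n|\nu|^2\leq1$, this proves \eqref{eq:goal}.
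\end{proof}

\subsection{Twisted products.}
\begin{proof}[Proof of theorem \ref{thm:susp}]
The map of $(x,t,\sigma)\in\Sigma\times S^1\times S^{l-1}$ in \eqref{eq:susp} is a Legendrian
immersion, with induced metric
\[
\tfrac13g_\Sigma+2\,dt^2+\tfrac23g_{S^{l-1}}.
\]
The vector $e^{-it}\sigma$ determines $(t,\sigma)$ up to the involution
$(t,\sigma)\mapsto(t+\pi,-\sigma)$, and $x$ is then determined by the first component. So
$\Sigma_l$ is embedded, and it is orientable when $l$ is even. Taking the complex determinant of a
tangent frame of the cone shows that its Lagrangian angle is $\theta_\Sigma(x)+(2k-l)t$, up to a
constant. This is harmonic for the product metric, and has no critical points when $l\neq2k$.

Now let $n=k+l\to\infty$. The Hessian of the angle stays bounded, while
\[
|Z|^2=\frac{3|\nabla\theta_\Sigma|^2+\frac12(l-2k)^2}{(n-2)^2}\longrightarrow\frac12
\]
uniformly. The group $O(l)$ preserves $\Sigma_l$, and any two points of $\Sigma_l$ can be moved by
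it into $\Sigma_2\subset\Sigma_l$. By \eqref{eq:reach}, the reach of $\Sigma_l$ is therefore at
least that of $\Sigma_2$. So theorem \ref{thm:criterion} applies, with $\Lambda$ independent of
$l$.
\end{proof}

\section{Brief comments on low dimensions.}\label{sec:low}

The forms used for theorems \ref{thm:main}(a) and \ref{thm:susp} are bounded by one on all
Lagrangian planes. So every positive multiple of those cones is minimising too. Among the cones
$C(p)$ with $H\neq0$, five is the least dimension in which this can happen. For $n=2$ that follows
from \cite{SW}, and the remaining cases are part (a) below.

\begin{prop}\label{prop:low}
\begin{enumerate}
\item If $n=3$ or $4$ and the $p_j$ are not all equal, then some positive integer multiple of
$C(p)$ is not minimising among Lagrangian integral currents.
\item For $m\geq5$ the cone $C(m,m,m+1)\subset\C^3$ has non-negative second variation for all
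Hamiltonians compactly supported away from the vertex.
\end{enumerate}
\end{prop}
\begin{proof}
By Oh's formula \cite{Oh}, the second variation in the direction $J\nabla f$ is
\[
\int(\operatorname{div}\nabla f)^2-\caT(\nabla f,\nabla f),\qquad
\caT=2\la\mathrm{II},H\ra-d\theta^2.
\]
The tensor $\caT$ annihilates the radial direction. On the flat link it is parallel, with trace
$|H|^2>0$. Write $f=r^{2-n/2}f_0$ and take the Fourier transform of $f_0$, with frequency
$\varsigma$ in $\log r$ and frequency $k$ on the link. The second variation has symbol
\[
(|k|^2+\varsigma^2-b)^2+4\varsigma^2-\caT(k,k),\qquad b=n(4-n)/4.
\]
Its minimum over $\varsigma$ is $q(k)=(|k|^2-b)^2-\caT(k,k)$.

For $n=3,4$ we have $b\geq0$, so $q(k)<0$ for a suitable $k$ in a positive direction of $\caT$. We
may take $k$ to be a frequency of a finite cover of the link. The cone over that cover then has a
compactly supported Lagrangian deformation of smaller volume, which proves (a).

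For $p=(m,m,m+1)$ put $\kappa^2=(m+1)/(2m)$. In the coordinates $\phi_j$ the link has the
orthonormal frame $(-\kappa,-\kappa,1/\kappa)$, $\sqrt{1+\kappa^2}\,(1,-1,0)$. Using
$\la\mathrm{II}(v,v),Jv\ra=\sum p_jv_j^3/N$ we find, in this frame,
\[
q(k)=\big(k_1^2+k_2^2-\tfrac34\big)^2+\frac{2k_1^2}{m+1}-\frac{2k_2^2}m.
\]
On the link itself $k_2\in\sqrt{1+\kappa^2}\,\Z$. So either $k_2=0$ or
$k_2^2\geq\frac32+\frac1{2m}$. In the second case $(k_2^2-\frac34)^2\geq2k_2^2/m$ when $m\geq5$.
Hence $q\geq0$ in both cases.
\end{proof}

Thus stability alone cannot exclude non-minimal HSL tori in $\CP^2$ as links of singularities, even
in spectral genus zero. Whether any of their cones is minimising in $\C^3$ itself remains open.

\appendix
\section{The equal weight calibration.}\label{app}

Here we prove proposition \ref{prop:base}. Let $e_k$ be the elementary symmetric functions of
$X\in\Delta$, and write $y=e_n=P^2$.

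\subsection{Preliminaries.}
For each of the pairs $(P^2,0)$ and $(0,d(P^2))$, the coefficient $h_j$ in \eqref{eq:Xi} is a
smooth multiple of $\prod_{i\neq j}x_i$. The forms $x_i\,d\phi_i$ are smooth, so $\Xi$ is smooth
away from the origin. For $(P^2,0)$ it also vanishes on the coordinate hyperplanes. The function
$P$ is locally Lipschitz, vanishes on those hyperplanes and is smooth off them. So the form
belonging to $(P^3,0)$ is $C^1$. By continuity and lemma \ref{lem:comass}(a), it remains to study
the eigenvalues of $M$ in the interior of $\Delta$. Their values at $o$ are immediate from
\eqref{eq:M}.

\begin{lem}\label{lem:smooth}
Let $f$ be a symmetric polynomial which is affine in each variable. Let $f_k$ be its value at the
point of $\Delta$ with $k$ coordinates equal to $n/k$, and let $f_*=\max_{k<n}f_k$. Then
$f\leq yf_n+(1-y)f_*$ on $\Delta$.
\end{lem}
\begin{proof}
Among the maximum points of $f-(f_n-f_*)y$ choose one with as many zero coordinates as possible.
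With $X_i+X_j$ and the other coordinates fixed, this function is affine in $X_iX_j$. If $X_i$ and
$X_j$ were unequal and non-zero it would be constant in $X_iX_j$, and we could create another zero.
So the non-zero coordinates are equal, and the maximum is $f_*$.
\end{proof}

Applying this to $f=e_{n-1}-ny$, and using $\sum1/X_j\geq n$, gives
\begin{equation}\label{eq:sym}
0\leq e_{n-1}-ny\leq\kappa_n(1-y),\qquad\kappa_n=\Big(\frac n{n-1}\Big)^{n-1}.
\end{equation}

\subsection{The case $n\geq5$.}
The squared norm of $dy$ for the metric $g$ on $\Delta$ is $y^2(\sum1/X_j-n)=y(e_{n-1}-ny)$. So by
\eqref{eq:M}, $M$ has rank at most two, with
\[
\lambda_1+\lambda_n=P,\qquad\lambda_1\lambda_n=-(e_{n-1}-ny)/n.
\]
In particular $-\lambda_1\leq\lambda_n\leq0$. By \eqref{eq:sym} and $1-y\leq2(1-P)$,
\[
(1-\lambda_1)(1-\lambda_n)\geq(1-2\kappa_n/n)(1-P).
\]
Now $2\kappa_5=625/128<5$, and $2\kappa_n<6$ for all $n$. Hence $1-\lambda_1\geq c(1-P)$, and
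$\sum\lambda_j^2\leq2$. Since $P$ has a unique maximum at $o$, which is non-degenerate, the
assertions follow.

\subsection{The case $n=4$.}
With $r_j=\sqrt{X_j}$, equation \eqref{eq:M} gives
\[
M_{ij}=P\Big(\frac{1-\delta_{ij}}{2r_ir_j}-\frac{3(1-P)}{16}\Big(\frac{r_i}{r_j}+\frac{r_j}{r_i}\Big)
+\frac{1-2P}8\,r_ir_j\Big).
\]
This is a diagonal matrix plus a matrix of rank at most two. Put
\[
R=4+e_3-2P-e_2=(1-P)^2-\prod_j(1-X_j).
\]
Expanding, with $e_1=4$ and $b=(1+P)^2$, one obtains
\begin{align}
2\tr M^2&=e_2-\tfrac9{16}(4-b)\,e_3+\tfrac14(18-7b)\,y,\label{eq:tr}\\
128\det(I-M)&=c_1R+6P(1-P)^2(8+P)(5+3P)\notag\\
&\qquad+(1-P)\,q_1\,(e_3-4P),\label{eq:minus}\\
128\det(I+M)&=c_2R+4P(5+16P+7P^2)+q_2\,(e_3-2P),\label{eq:plus}
\end{align}
where
\begin{align*}
c_1&=32-22P+23P^2+12P^3-9P^4,\\
c_2&=32+22P-17P^2-24P^3-9P^4,\\
q_1&=22-P-24P^2-9P^3,\\
q_2&=22-49P-19P^2-3P^3+9P^4.
\end{align*}
On $[0,1]$ we have $c_1>0$, $c_2>0$ and $c_2>q_2$.

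We also have $R\geq0$. This is clear unless two of the $X_j$ are greater than $1$ and two are less
than $1$. In that case, replacing each of these pairs by its mean increases both $P$ and
$\prod(1-X_j)$, and so decreases $R$. It leads to a point $(1+v,1+v,1-v,1-v)$, at which $R=0$.

\smallskip\noindent\textit{The inequality $\tr M^2\leq2$.}
Apply lemma \ref{lem:smooth} to the right hand side of \eqref{eq:tr}, with $b$ frozen at its value
at the point in question. We have $f_1=0$, $f_2=4$, $f_3=4b/3$ and $f_4=(3+b)/2$. Since
$b\leq2(1+y)\leq4$,
\[
2\tr M^2\leq\tfrac72y+\max\big\{4(1-y),\ \tfrac83(1-y^2)\big\}\leq4.
\]

\smallskip\noindent\textit{The inequality $\det(I-M)>0$ for $0<P<1$.}
By \eqref{eq:sym}, with $\kappa_4=64/27$,
\[
-4P(1-P)\leq e_3-4P\leq3(1-P).
\]
If $q_1\geq0$, then \eqref{eq:minus} is at least $(240-88)P(1-P)^2$. If $q_1<0$, then $P>\frac12$
and $q_1\geq-12$, so \eqref{eq:minus} is at least $(120-36)(1-P)^2$.

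\smallskip\noindent\textit{The inequality $\det(I+M)>0$ for $0<P\leq1$.}
First suppose $e_3<2P$, and order the coordinates so that $X_1\geq\dots\geq X_4$. Since
$e_3\geq X_1X_2(X_3+X_4)\geq2P\sqrt{X_1X_2}$, we have $X_1X_2<1$. Thus
$X_1(4-X_1)\leq3X_1X_2<3$, which forces $X_1>3$ and $e_2<3+\frac13$. Using $e_3\geq4P^2$,
\[
R-(2P-e_3)>\tfrac23-4P+8P^2>0.
\]
As $c_2>\max(q_2,0)$, it follows that \eqref{eq:plus} is positive.

Now suppose $e_3\geq2P$. There is nothing to prove unless $q_2<0$, and then $P>\frac14$. By
\eqref{eq:sym}, $e_3-2P\leq\frac{64}{27}-2P+\frac{44}{27}P^2$, which is at most $2$ on
$[\frac14,1]$. So \eqref{eq:plus} is at least
\[
44-78P+26P^2+22P^3+18P^4\geq\tfrac{35}2-12P>0,
\]
where we used $P^2\geq P-\frac14$ and $P^3\geq P^4\geq P-\frac12$.

\smallskip
Thus neither $1$ nor $-1$ is an eigenvalue of $M$ on the interior of $\Delta$ with $o$ removed,
which is a connected set. By \eqref{eq:tr}, $M\to0$ at a vertex of $\Delta$. So all the eigenvalues
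lie in $(-1,1)$ throughout that set. This completes the proof of proposition \ref{prop:base}.\qed

\begin{thebibliography}{99}

\bibitem{BOS} A.~Bhattacharya, G.~Orriols \& A.~Skorobogatova, \textit{Sharp partial regularity of
Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.

\bibitem{CLU} I.~Castro, H.~Li \& F.~Urbano, \textit{Hamiltonian-minimal Lagrangian submanifolds in
complex space forms}, Pacific J. Math. 227 (2006).

\bibitem{CY} J.~Chen \& Y.~Yuan, \textit{Hamiltonian stationary cones with isotropic links},
Pacific J. Math. 295 (2018).

\bibitem{Fed1} H.~Federer, \textit{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959).

\bibitem{Fed} H.~Federer, \textit{Geometric measure theory}, Springer, 1969.

\bibitem{GLO} F.~Gaia, X.~Li \& G.~Orriols, \textit{All stable Schoen--Wolfson cones are
minimizing}, arXiv:2611.27966.

\bibitem{HL} R.~Harvey \& H.~B.~Lawson, \textit{Calibrated geometries}, Acta Math. 148 (1982).

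\bibitem{HK} M.~Haskins \& N.~Kapouleas, \textit{Twisted products and $SO(p)\times SO(q)$-invariant
special Lagrangian cones}, arXiv:1005.1419.

\bibitem{HR} F.~H\'elein \& P.~Romon, \textit{Hamiltonian stationary tori in the complex projective
plane}, arXiv:math/0310095.

\bibitem{HM} R.~Hunter \& I.~McIntosh, \textit{The classification of Hamiltonian stationary
Lagrangian tori in $\CP^2$ by their spectral data}, arXiv:1004.1968.

\bibitem{Iri} H.~Iriyeh, \textit{Hamiltonian minimal Lagrangian cones in $\C^m$}, Tokyo J. Math. 28
(2005).

\bibitem{Law} G.~R.~Lawlor, \textit{A sufficient criterion for a cone to be area-minimizing}, Mem.
Amer. Math. Soc. 91 (1991), no.~446.

\bibitem{Mir} A.~E.~Mironov, \textit{New examples of Hamilton-minimal and minimal Lagrangian
manifolds in $\C^n$ and $\CP^n$}, Sb. Math. 195 (2004).

\bibitem{Oh} Y.-G.~Oh, \textit{Volume minimization of Lagrangian submanifolds under Hamiltonian
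deformations}, Math. Z. 212 (1993).

\bibitem{Orr} G.~Orriols, \textit{Existence and partial regularity of Legendrian area-minimizing
currents}, arXiv:2406.09378.

\bibitem{SW} R.~Schoen \& J.~Wolfson, \textit{Minimizing area among Lagrangian surfaces: the
mapping problem}, J. Differential Geom. 58 (2001), 1--86.

\bibitem{Zh} Y.~Zhang, \textit{Some configuration results for area-minimizing cones},
arXiv:2510.17240.

\end{thebibliography}
\end{document}
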